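\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ent}{Ent}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\makeatletter
\let\c@equation=\c@subsection
\let\theequation=\thesubsection
\makeatother

\title{Betti numbers of covers of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the finite covers of a random 3-manifold of fixed Heegaard genus $g \geq 2$. We show that the probability of having a cover of a given degree with positive first Betti number tends to $0$, exponentially fast in the length $\ell$ of the gluing word. This answers a question of Dunfield and Thurston for every genus and every covering group. The probability still tends to $0$ if the degree is allowed to grow like a small multiple of $\log \ell / \log\log \ell$. Both results also hold for random integer homology spheres of genus $g \geq 3$. We end by comparing with random surface bundles.
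\end{abstract}

\maketitle

\section{Introduction}

Every closed hyperbolic 3-manifold has a finite cover with positive first Betti number $b_1$, by a theorem of Agol \cite{Agol}. To find out how common such covers are, Dunfield and W.~Thurston \cite{DT} introduced random 3-manifolds, obtained by gluing two handlebodies of genus $g$ along a random word of length $\ell$ in the mapping class group (see Section~\ref{sec-random}). They showed that covers with a prescribed group $Q$ occur with a definite limiting probability, which is often positive. They then asked how likely it is that such a cover has $b_1 > 0$ \cite[\S 9]{DT}. We answer this for all $g$ and $Q$.

\begin{theorem}\label{thm-fixed}
Fix $g \geq 2$ and $n \geq 1$, and let $M$ come from a random Heegaard splitting of genus $g$ and complexity $\ell$. There are constants $C_n, c_n > 0$ such that
\[
P\{ M \text{ has a cover of degree at most $n$ with } b_1 > 0 \} \leq C_n e^{-c_n \ell}.
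\]
In particular, for every finite group $Q$, the probability of a $Q$-cover with $b_1 > 0$ tends to $0$. The same holds for random integer homology spheres of genus $g \geq 3$.
\end{theorem}

Dunfield and Thurston proved that the limit is $0$ for trivial $Q$, and for abelian $Q$ in genus $2$ \cite[Cor.~8.5 and \S 9]{DT}. Rivin treated solvable $Q$ \cite[Thm.~11.5]{Rivin}. Sawin and Wood allowed all covers of a given degree, but only in the further limit $g \to \infty$ \cite[Prop.~9.6]{SW}. Theorem~\ref{thm-fixed} restricts neither the group nor the genus.

We can also let the degree grow with $\ell$. Since $M$ is hyperbolic with probability tending to $1$ \cite{Maher}, the next result is a lower bound for the degree in Agol's theorem.

\begin{theorem}\label{thm-growing}
In either setting of Theorem~\ref{thm-fixed}, there is a constant $C$ such that, for all $n \geq 2$ and $\ell \geq 2$,
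\[
P\{ M \text{ has a cover of degree at most $n$ with } b_1 > 0 \} \leq n^{Cn}\, \ell^{-1/5}.
\]
Hence there is $c > 0$ such that, with probability tending to $1$, every cover of $M$ of degree at most $c \log \ell / \log \log \ell$ is a rational homology sphere.
\end{theorem}

We have no reason to think that this growth rate is sharp. Cooper and Long showed that every finite group acts freely on a rational homology sphere \cite{CL}. Theorem~\ref{thm-fixed} lets us make the quotient hyperbolic of the least possible Heegaard genus.

\begin{corollary}\label{cor-action}
A finite group generated by $g \geq 2$ elements acts freely on a rational homology sphere so that the quotient is hyperbolic of Heegaard genus $g$.
\end{corollary}

Our approach comes from Dunfield and Wong's work on quantum invariants \cite{DW}. They read the invariant off a unitary representation of the mapping class group and pass to the closure of its image. Random words equidistribute in this compact group by the Ito--Kawada theorem, and a density theorem reduces the problem to a question about Haar measure. We do the same with the action on the homology of all degree $n$ covers of the Heegaard surface, taking the closure $p$-adically.

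The difficulty is that no density theorem is available for this action. Its image is understood for abelian covers \cite{Looijenga}, for covers that are trivial over a handle and extend over a handlebody in a compatible way \cite{GLLM}, and when the genus is large compared to the covering group \cite{LL}. In general even the absence of finite orbits is a conjecture of Putman and Wieland \cite{PW}. However, the only covers that concern us extend over a handlebody. For these, twists along meridians and Deligne's semisimplicity theorem give a substitute for density (Proposition~\ref{prop-transverse}). Hodge theory and lifted Dehn twists were combined in a related way by Boggi, Putman and Salter \cite{BPS}.

The handlebody really matters. For random surface bundles we prove an analogue of Theorem~\ref{thm-fixed} for those covers whose restriction to the fiber extends over a handlebody. Without that condition the analogue is false in genus $2$.

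\subsection{Outline}
Section~\ref{sec-random} fixes the two random models. In Section~\ref{sec-rep} we express the homology of a cover in terms of a symplectic representation and prove what we need about its image. Section~\ref{sec-dist} applies equidistribution, first to get a limiting distribution for the homology of covers and then, in quantitative form, to prove the results above. Surface bundles are the subject of Section~\ref{sec-bundle}.

\section{Random Heegaard splittings}\label{sec-random}

Let $\Sigma$ be a closed oriented surface of genus $g \geq 2$ with a base point, and put $\pi = \pi_1(\Sigma)$. Let $\Mod$ be the mapping class group of $\Sigma$ relative to the base point. We view it as a subgroup of $\mathrm{Aut}(\pi)$; it contains the inner automorphisms. The \emph{kernel} of a handlebody with boundary $\Sigma$ is the kernel of the map from $\pi$ to its fundamental group. A \emph{meridian} is an essential simple closed curve in $\Sigma$, missing the base point, that bounds a disc in the handlebody.

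Fix handlebodies $H$ and $H'$ with kernels $K$ and $K'$. For $w \in \Mod$, let $M_w$ be the union of $H$ and the handlebody with kernel $wK'$. Thus $\pi_1(M_w) = \pi / (K \cdot wK')$. We consider two choices of a subgroup $\Gamma \leq \Mod$.
\begin{itemize}
\item[(A)] $\Gamma = \Mod$, and $H$ and $H'$ are arbitrary. Taking $H' = H$ gives the random Heegaard splittings of \cite{DT}.
\item[(B)] $g \geq 3$, the union of $H$ and $H'$ is $S^3$, and $\Gamma$ is the kernel of the action of $\Mod$ on $H_1(\Sigma;\Z)$. This group is finitely generated \cite{Johnson}, and each $M_w$ with $w \in \Gamma$ is an integer homology sphere.
\end{itemize}
Let $\mu$ be a probability measure on $\Gamma$ whose support is finite, generates $\Gamma$, and contains the identity. The last condition is the usual way to avoid periodicity. Let $w_\ell$ be a product of $\ell$ independent elements with law $\mu$. The random manifold of \emph{complexity} $\ell$ is $M_{w_\ell}$.

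The base point is only a convenience, because $M_w$ does not change when $w$ is multiplied by an inner automorphism. Any such measure on the unbased group lifts to one on $\Gamma$: lift its support, and share the mass of the identity among the identity and the conjugations by generators of $\pi$.

We write $|w|$ for word length in the support of $\mu$ and its inverses. The letter $C$ denotes constants that depend only on $g$, $H$, $H'$ and $\mu$, and it may change from line to line. All covers are connected. Sections~\ref{sec-rep} and~\ref{sec-dist} apply to both models.

\section{Homology of covers via symplectic representations}\label{sec-rep}

Let $X_n$ be the set of subgroups of index $n$ in $\pi$. Each is a point stabilizer for some homomorphism $\pi \to S_n$, so $|X_n| \leq (n!)^{2g}$. The cover $\Sigma_\Delta$ corresponding to $\Delta \in X_n$ has genus $d = n(g-1)+1$. Let $V_\Delta = \Delta^{\mathrm{ab}} = H_1(\Sigma_\Delta; \Z)$, with its intersection form $\omega$. An element $w \in \Mod$ permutes $X_n$ and induces symplectic isomorphisms $V_\Delta \to V_{w\Delta}$. This gives a representation
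\[
\rho \colon \Mod \to \GL(V), \qquad V = \bigoplus_{\Delta \in X_n} V_\Delta.
\]
The stabilizer of $\Delta$ in $\Gamma$ is denoted $\Gamma_\Delta$. It has index at most $|X_n|$.

The cover $\Sigma_\Delta$ extends over a handlebody with kernel $J$ exactly when $J \subset \Delta$. The extension is then a handlebody of genus $d$. The image $L_\Delta(J)$ of $J$ in $V_\Delta$ is the kernel of the map to the homology of this handlebody, so it is a Lagrangian direct summand.

Every degree $n$ cover of $M_w$ has the form $M_{w,\Delta}$ for some $\Delta \in X_n$ containing $K$ and $wK'$. We have
\begin{equation}\label{eq-homology}
H_1(M_{w,\Delta};\Z) = V_\Delta \big/ \big(L_\Delta(K) + L_\Delta(wK')\big), \quad L_\Delta(wK') = \rho(w) L_{w^{-1}\Delta}(K').
\end{equation}
Choose bases $x_i$ of $L_\Delta(K)$ and $y_j$ of $L_\Delta(wK')$, and put
\[
D_\Delta(w) = \big| \det \big( \omega(x_i, y_j) \big) \big|.
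\]
This integer is $0$ exactly when the two Lagrangians meet nontrivially, that is, when $b_1(M_{w,\Delta}) > 0$. Otherwise it is the order of $H_1(M_{w,\Delta};\Z)$. If $K \subset \Delta$ but $wK' \not\subset \Delta$, we set $D_\Delta(w) = 1$. By (\ref{eq-homology}), whether a prime $p$ divides $D_\Delta(w)$ depends only on $\rho(w)$ modulo $p$.

\begin{lemma}\label{lem-size}
If $D_\Delta(w) \neq 0$, then it has at most $Cn(|w|+1)$ prime divisors.
\end{lemma}

\begin{proof}
We may assume $wK' \subset \Delta$. The group $\pi_1(M_w)$ has a presentation with $g$ generators and with relators of length at most $C^{|w|+1}$. Lifting it gives a presentation of $\pi_1(M_{w,\Delta})$ with $d$ generators and the same bound on the relators. The order of the abelianization divides a nonzero $d \times d$ minor of the relation matrix, so it is at most $C^{d(|w|+1)}$.
\end{proof}

\subsection{The image of $\rho$}
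The one deep fact that we need about $\rho$ is a consequence of Hodge theory.

\begin{proposition}\label{prop-semisimple}
The identity component of the Zariski closure of $\rho(\Gamma)$ is semisimple. In particular, each $V_\Delta \otimes \Q$ is a completely reducible representation of $\Gamma_\Delta$.
\end{proposition}

\begin{proof}
Deligne proved that, for a smooth projective morphism to a smooth connected complex variety, the Zariski closure of the monodromy group on the rational cohomology of a fiber has semisimple identity component \cite[4.2.6 and 4.2.9]{Deligne}.

Let $\Gamma_0 \leq \Mod$ be a finite-index subgroup that fixes every $\Delta \in X_n$ and acts trivially on $H_1(\Sigma; \Z/3)$. The corresponding cover $B$ of the moduli space of pointed curves is a smooth quasi-projective variety. It carries a smooth projective family of curves with a section, whose total space has fundamental group $\pi \rtimes \Gamma_0$. The subgroups $\Delta \rtimes \Gamma_0$ define finite covers of the total space, which are algebraic by the Riemann existence theorem. Their disjoint union is smooth and projective over $B$, and its monodromy on first homology is $\rho|_{\Gamma_0}$. This proves the first claim in model (A).

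In model (B) the group $\Gamma$ is normal in $\Mod$, and a closed connected normal subgroup of a semisimple group is semisimple. Finally, $\Gamma_\Delta$ has finite index in $\Gamma$, so the Zariski closure of its image is reductive.
\end{proof}

Next we choose some meridians of $H$, once and for all.

\begin{lemma}\label{lem-meridians}
There is a finite set $\mathcal C$ of meridians of $H$, whose Dehn twists lie in $\Gamma$, with the following property. Suppose that $w \in \Gamma$ and that $\Delta \in X_n$ contains $K$ and $wK'$. Then $L_\Delta(K) \cap L_\Delta(wK')$ lies in the subspace $E \subset V_\Delta \otimes \Q$ spanned by the lifts of the curves in $\mathcal C$.
\end{lemma}

\begin{proof}
Let $a_1, \dots, a_g$ be meridians whose discs cut $H$ into a ball. They normally generate $K$, so their lifts span $L_\Delta(K)$. In model (A) we take $\mathcal C = \{a_1, \dots, a_g\}$.

In model (B) we need separating curves. Fix $i$ and a point $q \in a_i$. The group $\pi_1(H,q)$ is generated by $g$ simple closed curves $b \subset \Sigma$ that cross $a_i$ exactly once, at $q$. Indeed, take a curve dual to $a_i$ together with its band sums with the curves dual to the other $a_j$. For each such $b$, the boundary of a regular neighborhood of $a_i \cup b$ is separating. It is also a meridian, being a band sum of two copies of $a_i$. Let $\mathcal C$ consist of these curves, for all $i$ and $b$.

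The lifts of the curve made from $b$ are homologous to the differences $\tilde a - \tilde a'$, where $\tilde a$ and $\tilde a'$ are the lifts of $a_i$ through the two ends of a lift of $b$. Since $\pi_1(H,q)$ acts transitively on the fiber over $q$, the space $E$ contains the difference of any two lifts of $a_i$. The $a_i$ are linearly independent in $H_1(\Sigma;\Q)$, so $E$ is the kernel of the projection $L_\Delta(K) \otimes \Q \to H_1(\Sigma;\Q)$. A class in $L_\Delta(K) \cap L_\Delta(wK')$ projects to a class that dies in both handlebodies of $M_w$. That class is zero because $M_w$ is a homology sphere.
\end{proof}

Let $u \in \Gamma$ be the product, in any order, of the right-handed twists along the curves of $\mathcal C$. Suppose $K \subset \Delta$. Each curve of $\mathcal C$ lifts to $n$ closed curves in $\Sigma_\Delta$, and its twist lifts to the product of the twists along them. So $u \in \Gamma_\Delta$. Let $e_1, e_2, \dots$ be the classes of all these lifts. They lie in the Lagrangian $L_\Delta(K)$. Hence, for a suitable sign convention, $u$ acts on $V_\Delta \otimes \Q$ as $1+N$, where
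\begin{equation}\label{eq-twist}
Nx = \sum_k \omega(x,e_k)\, e_k, \qquad N^2 = 0, \qquad \omega(x,Nx) = \sum_k \omega(x,e_k)^2.
\end{equation}
In particular $\omega(x,Nx) > 0$ whenever $Nx \neq 0$. It follows that $\ker N = E^\perp$ and that the image of $N$ is $E$.

\begin{lemma}\label{lem-fixed}
The subspace $I = \bigcap_{\gamma \in \Gamma_\Delta} \gamma(\ker N)$ satisfies $I \cap E = 0$.
\end{lemma}

\begin{proof}
The subspace $I$ is $\Gamma_\Delta$-invariant, so it has an invariant complement $I'$ by Proposition~\ref{prop-semisimple}. The operator $N = u-1$ kills $I$ and preserves $I'$. So its image $E$ lies in $I'$.
\end{proof}

We will improve the position of two Lagrangians one dimension at a time, using the following observation.

\begin{lemma}\label{lem-pencil}
Let $\beta_t = \beta_0 + t\beta_1$ be a family of bilinear or sesquilinear pairings of finite-dimensional vector spaces. Suppose that $v$ and $v'$ lie in the left and right kernels of $\beta_0$, and that $\beta_1(v,v') \neq 0$. Then $\rank \beta_t > \rank \beta_0$ for all but finitely many $t$.
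\end{lemma}

\begin{proof}
Take a nonzero minor $\delta$ of $\beta_0$ of maximal size, and border it with the row of $v$ and the column of $v'$. The resulting minor of $\beta_t$ is a polynomial of the form $\delta\, \beta_1(v,v')\, t + O(t^2)$.
\end{proof}

Here is our substitute for a density theorem. The point is that one family of short words works for all gluings at once.

\begin{proposition}\label{prop-transverse}
Suppose $\Delta \in X_n$ contains $K$. There are elements $u_1, \dots, u_r$ of $\Gamma_\Delta$, with $r \leq 2d^2$, that have the following properties.
\begin{enumerate}
\item Each $u_i$ equals $\gamma u \gamma^{-1}$ for some $\gamma \in \Gamma_\Delta$ with $|\gamma| \leq 4d\,|X_n|$.
\item For $t \in \Z^r$ put $\sigma(t) = u_1^{t_1} \cdots u_r^{t_r}$. For every $w \in \Gamma$ there is a nonzero polynomial $F_w$, of degree at most $d$ in each variable, with
\[
D_\Delta\big(\sigma(t)\,w\big) = |F_w(t)| \quad \text{for all } t \in \Z^r.
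\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Schreier's lemma, $\Gamma_\Delta$ has a symmetric generating set whose elements have length at most $2|X_n|$. Let $I_k$ be the intersection of the subspaces $\gamma(\ker N)$, where $\gamma$ runs over products of at most $k$ of these generators. If $I_{k+1} = I_k$, then $I_k$ is invariant and so equals $I$. Therefore $I_{2d} = I$. We can thus choose $\gamma_1, \dots, \gamma_m$, with $m \leq 2d$ and $|\gamma_i| \leq 4d\,|X_n|$, so that the operators $N_i = \gamma_i N \gamma_i^{-1}$ have common kernel $I$. Let $u_1, \dots, u_r$ be the list $\gamma_1 u \gamma_1^{-1}, \dots, \gamma_m u \gamma_m^{-1}$ repeated $d$ times. Then (1) holds.

If $wK' \not\subset \Delta$, then the same is true with $\sigma(t)w$ in place of $w$, and we take $F_w = 1$. Otherwise, write $L = L_\Delta(K)$ and $\Lambda = L_\Delta(wK')$, with bases $x_a$ and $y_b$. Put $F_w(t) = \det\big(\omega(x_a, \sigma(t) y_b)\big)$. Each factor of $\sigma(t)$ acts on $V_\Delta$ as $1 + t_j N_i$ for some $i$, so $F_w$ has degree at most $d$ in each variable. It remains to show that $F_w \neq 0$.

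Suppose $L \cap \Lambda$ contains a vector $v \neq 0$. By Lemma~\ref{lem-meridians} we have $v \in E$, so $v \notin I$ by Lemma~\ref{lem-fixed}. Hence $N_i v \neq 0$ for some $i$. Since $\gamma_i$ is symplectic, (\ref{eq-twist}) gives $\omega(v, N_i v) > 0$. Consider the pairings
\[
\beta_s(x,y) = \omega\big(x, (1+sN_i)y\big), \qquad x \in L \otimes \Q, \quad y \in \Lambda \otimes \Q.
\]
The rank of $\beta_s$ is $d - \rank\big(L \cap (1+sN_i)\Lambda\big)$, and $v$ lies in both kernels of $\beta_0$. By Lemma~\ref{lem-pencil}, there is an integer $s$ such that replacing $w$ by $\gamma_i u^s \gamma_i^{-1} w$ lowers the rank of $L \cap \Lambda$.

The new element again lies in $\Gamma$ and maps $K'$ into $\Delta$, so we may repeat this step. After at most $d$ steps we have $L \cap \Lambda = 0$. The product of the elements used is $\sigma(t)$ for some $t$ with at most one nonzero entry in each of the $d$ blocks. For this $t$ we have $F_w(t) \neq 0$.
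\end{proof}

\section{Distribution of the homology of covers}\label{sec-dist}

We begin with a limiting distribution, following the pattern of \cite[\S 4]{DW}. Fix a prime $p$, and let $G$ be the closure of $\rho(\Gamma)$ in the compact group $\GL(V \otimes \Z_p)$. The Ito--Kawada theorem \cite{KI} says that if the support of a probability measure on a compact metrizable group contains the identity and generates a dense subgroup, then its convolution powers converge weakly to Haar measure. So $\rho(w_\ell)$ equidistributes in $G$.

\begin{lemma}\label{lem-null}
Let $U \subset G$ be open and closed, and let $F$ be a polynomial in the matrix entries that is nonzero on a dense subset of $U$. Then the zero set $Z$ of $F$ in $U$ has Haar measure $0$, and $P\{\rho(w_\ell) \in Z\} \to 0$.
\end{lemma}

\begin{proof}
A closed subgroup of $\GL(V \otimes \Z_p)$ is a $p$-adic Lie subgroup \cite{Serre}. So $U$ is a finite union of coordinate balls on which $F$ is a convergent power series and Haar measure has the same null sets as the coordinate measure. None of these series vanishes identically, so $Z$ is null. The second claim follows from weak convergence, since $Z$ is closed.
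\end{proof}

\begin{theorem}\label{thm-limit}
Fix $n$ and $p$. Consider the unordered list of groups $H_1(\tilde M; \Z_p)$, where $\tilde M$ runs over the covers given by the subgroups of index $n$ in $\pi_1(M_{w_\ell})$. As $\ell \to \infty$, this list converges in distribution. The limit does not depend on $\mu$, and it is supported on lists of finite groups.
\end{theorem}

\begin{proof}
Each $A \in G$ permutes the summands of $V \otimes \Z_p$. For $\Delta \supset K$ and $\Delta' \supset K'$, let $U_{\Delta,\Delta'}$ be the open and closed set of those $A$ that take the $\Delta'$ summand to the $\Delta$ summand. To $A \in G$ we attach the list of groups
\[
(V_\Delta \otimes \Z_p) \big/ \big( L_\Delta(K) \otimes \Z_p + A\, (L_{\Delta'}(K') \otimes \Z_p) \big),
\]
with one entry for each pair such that $A \in U_{\Delta,\Delta'}$. By (\ref{eq-homology}), this is the list in the theorem when $A = \rho(w_\ell)$. Each list of finite groups occurs on an open and closed subset of $G$, so its probability converges to the Haar measure of that subset.

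It remains to see that infinite groups occur only on a null set. On $U_{\Delta,\Delta'}$ the displayed group is infinite exactly when a certain determinant vanishes, and at $A = \rho(w)$ this determinant is $\pm D_\Delta(w)$. Suppose $\rho(w) \in U_{\Delta,\Delta'}$ and $k \geq 1$. Choose $e \geq 1$ so that $\rho(u)^e \equiv 1$ modulo $p^k$. Then $\rho(\sigma(t)w) \equiv \rho(w)$ modulo $p^k$ for all $t \in e\Z^r$. The polynomial $F_w$ of Proposition~\ref{prop-transverse} does not vanish on all of $e\Z^r$. So the determinant is nonzero on a dense subset of $U_{\Delta,\Delta'}$, and Lemma~\ref{lem-null} applies.
\end{proof}

Theorem~\ref{thm-limit} already shows that the probability in Theorem~\ref{thm-fixed} tends to $0$. To get rates, we replace $G$ by its reductions modulo many primes. This kind of argument is familiar from the sieve methods of \cite{Kowalski, LM}. Here Proposition~\ref{prop-transverse} spares us from having to identify the reductions, or even to reach equidistribution in them.

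Let $G_p$ be the image of $\Gamma$ in $\GL(V/pV)$, and let $\nu_{p,\ell}$ be the law of the image of $w_\ell$. We write $\|\nu - \nu'\| = \max_Y |\nu(Y) - \nu'(Y)|$ for total variation distance.

\begin{proposition}\label{prop-inequality}
Suppose $\Delta \in X_n$ contains $K$. Let $T \geq 1$ be an integer and $\mathcal P$ a finite nonempty set of primes. With $R = (2n)^{Cn}\, T$, we have
\[
P\{ D_\Delta(w_\ell) = 0 \} \leq \frac{2d^3}{T} + \frac{Cn(\ell + R + 1)}{|\mathcal P|} + \max_{p \in \mathcal P,\ |\gamma| \leq R} \| \gamma \nu_{p,\ell} - \nu_{p,\ell} \|.
\]
\end{proposition}

\begin{proof}
Choose $t \in \{1, \dots, T\}^r$ and $p \in \mathcal P$ uniformly, independently of each other and of $w_\ell$. By Proposition~\ref{prop-transverse}(1),
\[
|\sigma(t)| \leq 2d^2 \big( 8d\,|X_n| + T|u| \big) \leq R.
\]
Write $\epsilon$ for the last term in the statement. Divisibility of $D_\Delta(w)$ by $p$ depends only on the image of $w$ in $G_p$, so
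\[
P\{ D_\Delta(w_\ell) = 0 \} \leq P\{ p \text{ divides } D_\Delta(w_\ell) \} \leq P\{ p \text{ divides } D_\Delta(\sigma(t) w_\ell) \} + \epsilon.
\]
Now condition on $w_\ell$. The nonzero polynomial $F_{w_\ell}$ has total degree at most $rd \leq 2d^3$. By the Schwartz--Zippel lemma it vanishes at $t$ with probability at most $2d^3/T$. When it does not vanish, Lemma~\ref{lem-size} shows that at most $Cn(\ell+R+1)$ primes divide $D_\Delta(\sigma(t)w_\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fixed}]
There are finitely many subgroups of index at most $n$ in $\pi$, so it suffices to bound $P\{D_\Delta(w_\ell) = 0\}$ for one $\Delta \supset K$. In this proof, constants may depend on $n$.

Salehi Golsefidy and Varj\'u proved that if a finitely generated subgroup of $\GL_k(\Z)$ has Zariski closure with perfect identity component, then the Cayley graphs of its reductions modulo primes, with respect to a fixed finite symmetric generating set, are expanders \cite[Thm.~1]{SGV}. This applies to $\rho(\Gamma)$ by Proposition~\ref{prop-semisimple}. If $f \in \ell^2(G_p)$ is a unit vector orthogonal to the constants, then
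\[
\Big\| \sum_s \mu(s)\, sf \Big\|_2^2 \leq 1 - \mu(1) \sum_s \mu(s) \| sf - f \|_2^2 \leq e^{-2\kappa},
\]
where $\kappa > 0$ is independent of $p$. Hence $\nu_{p,\ell}$ is within $|G_p|^{1/2} e^{-\kappa \ell}$ of the uniform measure. With $B = (\rank V)^2$, it follows that $\|\gamma\nu_{p,\ell} - \nu_{p,\ell}\| \leq 2p^B e^{-\kappa\ell}$ for every $\gamma \in \Gamma$.

Put $\eta = \kappa/(6B)$. For large $\ell$, apply Proposition~\ref{prop-inequality} with $T = \lceil e^{\eta \ell} \rceil$ and with $\mathcal P$ the set of primes up to $e^{3\eta\ell}$. By Chebyshev's bound, $|\mathcal P|$ is at least a constant times $e^{3\eta\ell}/\ell$. The three terms are then $O(e^{-\eta\ell})$, $O(\ell e^{-2\eta\ell})$ and $O(e^{-\kappa\ell/2})$.
\end{proof}

The argument gives no control on how $\kappa$ varies with $n$. For covers of growing degree we use instead a weak form of equidistribution that holds in every finite group. It is a standard entropy estimate; compare \cite{EK, BDKY}.

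\begin{lemma}\label{lem-entropy}
For all $n$, $p$, $\ell \geq 1$ and $\gamma \in \Gamma$, we have
\[
\| \gamma \nu_{p,\ell} - \nu_{p,\ell} \| \leq C\, |\gamma| \sqrt{ \frac{\log |G_p|}{\ell} }.
\]
\end{lemma}

\begin{proof}
Write $\nu_j = \nu_{p,j}$, and let $\Ent$ denote Shannon entropy. As $0 \leq \Ent(\nu_j) \leq \log|G_p|$ for all $j$, there is some $j < \ell$ with $\Ent(\nu_{j+1}) - \Ent(\nu_j) \leq \log|G_p| / \ell$. Since $\nu_{j+1} = \sum_s \mu(s)\, s\nu_j$, this difference is the $\mu$-average of the relative entropy of $s\nu_j$ with respect to $\nu_{j+1}$. By Pinsker's inequality,
\[
2 \sum_s \mu(s)\, \| s\nu_j - \nu_{j+1} \|^2 \leq \frac{\log|G_p|}{\ell}.
\]
Comparing the term for $s$ with the term for the identity gives $\|s\nu_j - \nu_j\| \leq C\sqrt{\log|G_p|/\ell}$ for each $s$ in the support of $\mu$. Convolving on the right does not increase total variation distance, so the same bound holds for $\nu_\ell$. Left translation preserves this distance. The bound therefore holds for $s^{-1}$ as well, and the lemma follows from the triangle inequality.
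\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-growing}]
Let $\Delta \in X_k$ contain $K$, where $k \leq n$. Apply Proposition~\ref{prop-inequality} in degree $k$, with $T = \lceil \ell^{1/4} \rceil$ and with $\mathcal P$ the set of the first $\ell^2$ primes. For $p \in \mathcal P$ we have $\log p \leq C \log \ell$, and so
\[
\log |G_p| \leq (\rank V)^2 \log p \leq n^{Cn} \log \ell.
\]
Also $R \leq n^{Cn} \ell^{1/4}$. Using Lemma~\ref{lem-entropy} for the last term, we get
\[
P\{ D_\Delta(w_\ell) = 0 \} \leq n^{Cn} \big( \ell^{-1/4} + \ell^{-1} + \ell^{-1/4} \sqrt{\log \ell} \, \big) \leq n^{Cn} \ell^{-1/5}.
\]
There are at most $n (n!)^{2g}$ choices of $\Delta$, and summing over them proves the first claim. If $n \leq c \log\ell / \log\log\ell$ with $c \leq 1$ and $\ell$ large, then $n^{Cn} \leq \ell^{Cc}$. Any such $c$ with $Cc < 1/5$ gives the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-action}]
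Use model (A) with $H' = H$ and $\mu$ symmetric. Let $\Delta$ be the kernel of a surjection from $\pi$ to the given group $Q$ that factors through $\pi_1(H)$. If $w \in \Gamma_\Delta$, then $wK \subset \Delta$, so $M_w$ has a $Q$-cover. By equidistribution on the finite set $\Gamma/\Gamma_\Delta$, the probability that $w_\ell \in \Gamma_\Delta$ tends to a positive limit. On the other hand, $M_{w_\ell}$ is hyperbolic of Heegaard genus $g$ with probability tending to $1$ \cite{Maher}. By Theorem~\ref{thm-fixed}, its $Q$-covers are all rational homology spheres with probability tending to $1$. So for large $\ell$ these three events can occur together.
\end{proof}

\section{Random surface bundles}\label{sec-bundle}

Now let $\Gamma = \Mod$, and let $MT_w$ be the mapping torus of $w$. A finite cover of $MT_w$ is again a surface bundle, so it has $b_1 \geq 1$. Its fiber is $\Sigma_\Delta$, where $\Delta$ is the intersection of its fundamental group with $\pi$. Call the cover \emph{bounding} if $\Sigma_\Delta \to \Sigma$ extends over some handlebody.

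\begin{theorem}\label{thm-bundle}
Fix $g \geq 2$ and $n \geq 1$. With probability tending to $1$, every bounding cover of $MT_{w_\ell}$ of degree at most $n$ has $b_1 = 1$.
\end{theorem}

\begin{proof}
Fix the index $j \leq n$ of $\Delta$, and take $\rho$ and $G$ in degree $j$, for any prime $p$. Let $W \subset V \otimes \C$ be the sum of the $V_\Delta \otimes \C$ for which $\Delta$ contains the kernel of some handlebody. This subspace is invariant, and we give it the direct sum of the intersection forms.

The monodromy of the cover is the restriction to $\Delta$ of $yw^k$, for some inner automorphism $y$ and some $k \geq 1$. The inner automorphisms act on $W$ through a finite normal subgroup of $\rho(\Gamma)$. Hence some power of $\rho(yw^k)$ is a positive power of $\rho(w)$. So if the cover has $b_1 > 1$, then $\rho(w)$ has an eigenvalue $\zeta$ on $W$ that is a root of unity. The degree of $\zeta$ is at most $\dim W$, which leaves finitely many possibilities. By Lemma~\ref{lem-null}, applied to the norm of $\det(\rho(w)|_W - \zeta)$, it suffices to show for each $\zeta$ that the $\rho(w)$ without the eigenvalue $\zeta$ on $W$ are dense in $G$.

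Let $c$ be a simple closed curve missing the base point. The $j!$-th power of its twist lifts to each $\Sigma_\Delta$ as a product of positive powers of the twists along the components of the preimage of $c$. It thus acts on $W$ as $1+N_c$ with $N_c^2 = 0$. As in (\ref{eq-twist}), the kernel of $N_c$ consists of the vectors orthogonal to these components, and $\omega(\bar v, N_c v) > 0$ when $N_c v \neq 0$.

The $N_c$ have no common kernel. To see this on the summand of $\Delta$, apply Lemma~\ref{lem-fixed} to a handlebody over which $\Sigma_\Delta$ extends. In model (A) the space $E$ is Lagrangian, so $I \subset \ker N = E$ and hence $I = 0$. A vector orthogonal to all lifts of all simple closed curves lies in $I \otimes \C$, so it is zero.

Suppose that $\rho(w)v = \zeta v$ with $0 \neq v \in W$, and choose $c$ with $N_c v \neq 0$. Consider the sesquilinear pairings on $W$ given by
\[
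\beta_t(x,y) = \omega\big( \bar x, \, ((1+tN_c)\rho(w) - \zeta)\, y \big).
\]
Since $\rho(w)$ is real and symplectic and $|\zeta| = 1$, the vector $v$ lies in both kernels of $\beta_0$. The coefficient of $t$ in $\beta_t(v,v)$ is $\zeta\, \omega(\bar v, N_c v) \neq 0$. By Lemma~\ref{lem-pencil}, multiplying $w$ on the left by a suitable power of the twist along $c$ lowers the dimension of the $\zeta$-eigenspace. We may choose this power to be as close as we like to the identity in $G$. Finitely many such steps remove the eigenvalue $\zeta$.
\end{proof}

Unlike the covers of a Heegaard splitting, the covers of a bundle need not be bounding, and this hypothesis cannot simply be dropped. Markovi\'c \cite{Markovic} showed that the Putman--Wieland conjecture fails in genus $2$: there are a finite-index subgroup $\Delta \leq \pi$ and a nonzero class in $V_\Delta$ that are both fixed by a finite-index subgroup $\Gamma_0 \leq \Mod$. For any $w$, some power $w^k$ with $1 \leq k \leq [\Mod : \Gamma_0]$ lies in $\Gamma_0$. The mapping torus of $w^k$ on $\Sigma_\Delta$ then covers $MT_w$ and has $b_1 \geq 2$. His example thus has the following consequence.

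\begin{proposition}
There is an $n$ such that every orientable genus $2$ surface bundle over the circle has a cover of degree at most $n$ with $b_1 \geq 2$.
\end{proposition}

\end{document}
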